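# One incident wave does not determine a sound-soft obstacle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schiffer's problem in inverse scattering asks whether a sound-soft obstacle is determined by the far-field pattern of one incident plane wave. We show that the answer is no in every dimension $n\ge2$. The two obstacles can be taken smooth, with two components each, or piecewise smooth and homeomorphic to a ball. In the plane the same holds for every nonzero entire incident field. We deduce counterexamples for the Lamé and Maxwell systems.

## 1. Introduction

An *obstacle* is a bounded Lipschitz open set $D\subset\mathbb R^n$ with $\mathbb R^n\setminus\overline D$ connected. Let $u^i$ be an entire solution of $(\Delta+k^2)u^i=0$, where $k>0$. The total field of the sound-soft obstacle $D$ is the unique $H^1_{\rm loc}$ solution of
$$(\Delta+k^2)u=0\ \text{ outside }\overline D,\qquad u|_{\partial D}=0,\qquad u-u^i\ \text{ radiating}.$$
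*Schiffer's problem* asks whether the far-field pattern of $u-u^i$ determines $D$ when $u^i$ is one fixed plane wave [5, 14]. It is different from the Schiffer–Pompeiu conjecture on Neumann eigenfunctions.

**Previous results.** Schiffer proved uniqueness from infinitely many waves [11]. For one plane wave, uniqueness is known in the following cases:

- obstacles that are small compared with the wavelength (Colton–Sleeman [6], Gintides [8]);
- sufficiently close obstacles (Stefanov–Uhlmann [19]);
- polygons and polyhedra (Cheng–Yamamoto [3], Alessandrini–Rondi [2], Liu–Zou [17]);
- nowhere analytic boundaries (Honda–Nakamura–Sini [9]).

A pair of obstacles fixed in advance is distinguished by almost every plane wave (H. Liu [15]); see also [13]. In elasticity, single-wave uniqueness for polyhedra of the third or fourth kind is due to Elschner–Yamamoto [7] and Liu–Xiao [16]. Hu–Rana–Vashisth [10] treat traction-free polygons.

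Liu and Xiao record the "widespread belief" that one measurement suffices in general. Proofs of acoustic uniqueness have been announced, for instance in [18], but the later literature treats the problem as open. We know of no earlier counterexample.

**Theorem 1.** *Let $n\ge2$ and $k>0$, and let $u^i\not\equiv0$ be an entire solution of the Helmholtz equation. If $n\ge3$, assume that $u^i$ is axially symmetric. In particular, $u^i$ may be any plane wave. Then there are sound-soft obstacles $D_1\subsetneq D_2$ whose total fields coincide outside $D_2$, and which therefore have the same far-field pattern. One can require either of the following.*

*(a) Each $D_j$ has $C^\infty$ boundary and two components.*

*(b) Each $\overline{D_j}$ is homeomorphic to a closed ball, and $\partial D_j$ is $C^\infty$ apart from four right-angled corners (edges, if $n\ge3$).*

Call a vector field on $\mathbb R^3$ a *torsional wave* if it has the form $w(X_1,|X'|)\,(0,-X_3,X_2)$, where $w$ is an entire axially symmetric Helmholtz solution in $\mathbb R^5$. An example is $w=e^{ikX_1}$.

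**Corollary 2.** *For every nonzero torsional incident wave there are two distinct smooth obstacles in $\mathbb R^3$ with the same elastic far-field pattern. This holds for the rigid boundary condition and for that of the fourth kind. It also holds for Maxwell's equations with perfectly conducting obstacles.*

We do not settle the case of obstacles that are both smooth and connected. Nor do we treat sound-hard obstacles, or elastic plane waves in $\mathbb R^3$.

**Idea of the proof.** We need a complex solution that vanishes on two different curves. We start from a closed cavity with a complex eigenfunction that continues through the cavity's floor and vanishes on a second, lower floor. We parametrize both floors by one conformal map. Vanishing on the lower floor then becomes a nonlinear equation with surjective linearization, apart from obstructions that express conservation of energy. Finally we cut a small hole in the roof and tune the amplitude of the incident wave so that no net energy passes through it.

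The tools are classical: reflection across analytic curves in the spirit of Lewy [12], scales of analytic function spaces, shape differentiation and Lyapunov–Schmidt reduction. Standard facts on the direct problem are in [4].

## 2. The closed cavity

### Reduction to the plane

For $n=2$ put $Z=X_1+iX_2$ and $V_L=0$. For $n\ge3$ write $X=(X_1,X')$, where the $X_1$-axis is the axis of $u^i$, and put $Z=X_1+i(|X'|-L)$ with $L$ large. We identify an axially symmetric function $u$ with its *profile* $c_n|X'|^{(n-2)/2}u$, where $c_n$ makes the $L^2$ norms agree. The Helmholtz equation becomes
$$(\Delta_Z+k^2+V_L)u=0,\qquad V_L=-\frac{(n-2)(n-4)}{4(L+\operatorname{Im}Z)^2}.$$
We identify planar sets with the bodies they sweep out. The value $L=\infty$ means $V_L=0$. By dilation we may choose $k$.

### Two models

Each model uses a conformal coordinate $\zeta=x+iy$, in which the equation reads $(\Delta+Q_L)u=0$.

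*The annular model*, for (a). Take $k=1$. For $a>0$ let
$$C(r)=J_1(r)Y_1(a)-Y_1(r)J_1(a),$$
and let $b$ and $c$ be the first and third zeros of $C$ in $(a,\infty)$. Put $Z=be^{-i\zeta}$ and
$$h=\log\frac ba,\quad H=\log\frac cb,\quad \mathcal C=(\mathbb R/2\pi\mathbb Z)\times(0,H),\quad u_0=C(be^y)e^{ix}.$$
The number $a$ is fixed by Lemma 5 below.

*The rectangular model*, for (b). Take $k^2=5$, $Z=\zeta$ and
$$h=\pi,\quad H=4\pi,\quad \mathcal C=(0,\pi)\times(0,H),\quad u_0=\sin x\sin2y+i\sin2x\sin y.$$
In Sections 2–4, solutions in this model are extended to be odd and $2\pi$-periodic in $x$.

We call $y=0$ the floor and $y=H$ the roof. Both models have the following properties.

- $0<h<H$.
- $u_0$ solves $(\Delta+Q_\infty)u_0=0$ everywhere and vanishes at $y=-h,0,H$.
- $u_1=\operatorname{Re}u_0$ and $u_2=\operatorname{Im}u_0$ form a basis of the Dirichlet kernel of $\Delta+Q_\infty$ in $\mathcal C$.
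- $Q_L$ is real and periodic in $x$. On any bounded subset of $\mathbb C^2$ it is holomorphic for large $L$ and converges uniformly to $Q_\infty=Q_\infty(y)$.

### Deformations

For $j=1,2$ let $\mathcal A^j_\rho$ be the space of $f=\sum f_me^{imx}$ with
$$\|f\|^2=\sum_m(1+m^2)^je^{2\rho|m|}|f_m|^2<\infty.$$
These spaces are algebras, uniformly in $\rho\ge0$. Their elements extend holomorphically to $|\operatorname{Im}x|<\rho$.

Fix real functions $\chi_1,\chi_2,\chi\in C_c^\infty(\mathbb R)$ of $y$, with disjoint supports, as follows:

- $\chi_1$ equals $1$ near $0$ and is supported in $|y|<h/2$;
- $\chi_2$ equals $1$ near $H$ and is supported in $y>h$;
- $\chi\ge0$ is nonzero and is supported in $(h,H)$.

Fix a band $|y-h|<\eta$ that misses these supports. By interior analytic regularity there is $\varepsilon>0$ such that every periodic solution of $(\Delta+Q_L)u=0$ in the band extends holomorphically to
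$$\mathcal N_{3\varepsilon}=\{(x,y)\in\mathbb C^2:|\operatorname{Im}x|<3\varepsilon,\ |y-h|<3\varepsilon\},$$
with
$$\sup_{\mathcal N_{3\varepsilon}}|u|\le \mathrm{const}\,\|u\|_{L^2(\text{band})}\tag{1}$$
uniformly for large $L$.

The shape parameter is $z=(\psi,s)$. Here $\psi\in\mathcal A^2_{h+\varepsilon}$, and $s$ is a real trigonometric polynomial of degree at most $m_0$, with $m_0$ fixed in Section 4. In the rectangular model we require that $s$ be even and that $\psi(-\bar\zeta)=-\overline{\psi(\zeta)}$. The parameters form a real Hilbert space. For small $z$ put
$$\varphi(\zeta)=\zeta+\psi(\zeta),\qquad \Gamma=\varphi(\mathbb R),\qquad\Sigma=\varphi(\mathbb R-ih),$$
$$\Theta_z(\zeta)=\zeta+\chi_1(y)\psi(x)+i\chi_2(y)s(x).$$
Then $\varphi$ is conformal and injective on $|y|<h+\varepsilon$. The diffeomorphism $\Theta_z$ takes the floor to $\Gamma$. In the rectangular model both maps preserve the lines $x=0$ and $x=\pi$, and we cut off $\Theta_z-\mathrm{id}$ outside a neighbourhood of $0\le x\le\pi$.

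Consider the following problem for $u\in H_0^1(\Theta_z\mathcal C)$ and $\lambda\in\mathbb C^2$:
$$(\Delta+Q_L)u=\chi\,(\lambda_1u_1+\lambda_2u_2),\qquad\int_{\mathcal C}\chi\,(u-u_0)u_j\,dx\,dy=0\quad(j=1,2).\tag{2}$$
It is Fredholm of index zero. At $z=0$, $L=\infty$ it is invertible, because the matrix $\int\chi u_ju_l$ is positive definite, and its solution is $(u_0,0)$. So for small $z$ and large $L$ it has a unique solution. The pair $(u\circ\Theta_z,\lambda)$ is smooth in $z$, with bounds uniform in $L$, and converges uniformly in $z$ as $L\to\infty$.

## 3. Continuation through the floor

**Lemma 3.** *Let $\psi$ be small and $L$ large. Let $u$ be a periodic $H^1$ solution of $(\Delta+Q_L)u=0$ between $\Gamma$ and $y=h+\eta$, vanishing on $\Gamma$. Then $u\circ\varphi$ extends from $0\le y\le h$ to a $C^2$ solution $U$ of*
$$\Delta U+qU=0\quad\text{on }|y|\le h,\qquad q=|\varphi'|^2\,Q_L\circ\varphi.\tag{3}$$
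*The pair $(U,U_y)|_{y=-h}\in\mathcal A^2_\varepsilon\times\mathcal A^1_\varepsilon$ is the image of $u|_{\mathcal N_{2\varepsilon}}$ under a linear operator that is bounded in the supremum norm. This operator is smooth in $\psi$, with bounds uniform in $L$, and converges uniformly in $\psi$ as $L\to\infty$.*

*Proof.* Write $|\partial|$ for the Fourier multiplier $|m|$. Let $\mathcal Y^j$ consist of the functions $U$ for which
$$y\mapsto e^{(h+\varepsilon-|y|)|\partial|}U(\cdot,y)$$
is continuous from $[-h,h]$ to $\mathcal A^j_0$. With the supremum norm in $y$ it is an algebra. The real and imaginary parts of $\psi(x+iy)$ lie in $\mathcal Y^2$, and those of $\psi'$ lie in $\mathcal Y^1$. By Taylor expansion of $Q_L$, the function $q\in\mathcal Y^1$ depends analytically on $\psi$.

For $\gamma\in\mathcal A^1_{h+\varepsilon}$, equation (3) with $U=0$ and $U_y=\gamma$ at $y=0$ is solved through
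$$U(\cdot,y)=\frac{\sinh(y|\partial|)}{|\partial|}\gamma-\int_0^y\frac{\sinh((y-y')|\partial|)}{|\partial|}(qU)(\cdot,y')\,dy'.$$
For $y'$ between $0$ and $y$, the kernel maps $\mathcal A^1_{h+\varepsilon-|y'|}$ to $\mathcal A^2_{h+\varepsilon-|y|}$ with a uniform bound. Volterra iteration therefore gives a unique solution $U\in\mathcal Y^2$, and $U_y\in\mathcal Y^1$. It is linear in $\gamma$ and analytic in $q$. It is $C^2$ because $\varepsilon>0$.

Define
$$T:\mathcal A^1_{h+\varepsilon}\to\mathcal A^1_\varepsilon,\qquad T\gamma=(U_y+iU)(\cdot,h).$$
At $\psi=0$, $L=\infty$ this is the multiplier $v_m'(h)+iv_m(h)$, where
$$v_m''=(m^2-Q_\infty)v_m,\qquad v_m(0)=0,\quad v_m'(0)=1.$$
The multiplier never vanishes, since $v_m$ is real, and it is asymptotic to $e^{|m|h}/2$. Hence $T$ is invertible for small $\psi$ and large $L$.

Put $R=(\partial_y+i)(u\circ\varphi)|_{y=h}$. Taylor expansion of $u$ in $\mathcal N_{2\varepsilon}$ shows that $R\in\mathcal A^1_\varepsilon$, and that $R$ is analytic in $\psi$ and bounded linear in $u$. Take $\gamma=T^{-1}R$.

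The difference $W=U-u\circ\varphi$ solves (3) for $0<y<h$. It vanishes at $y=0$ and satisfies $W_y+iW=0$ at $y=h$. Since $q$ is real, Green's identity gives $W=W_y=0$ at $y=h$. So $W=0$ by unique continuation. The dependence on $\psi$ and $L$ follows from the construction. ∎

Write
$$F=U(\cdot,-h),\qquad B=\partial_yu_0(\cdot,-h).$$
In the rectangular model $F$ is odd, and we restrict the target space accordingly. With $(u,\lambda)$ solving (2) and $\tau,\sigma\in\mathbb R$, define
$$\mathcal G_L(z,\tau,\sigma)=\big(\lambda-i\tau(1,i),\ F-i\sigma B\big)\in\mathbb C^2\times\mathcal A^2_\varepsilon.\tag{4}$$
Then $\mathcal G_\infty(0)=0$.

The unknown $\sigma$ is harmless. Since $U$ vanishes at $y=0$, Green's identity gives $\operatorname{Im}\int\overline UU_y\,dx=0$ at $y=-h$. If $F=i\sigma B$, this reads $\sigma\operatorname{Re}\int\overline B\,U_y\,dx=0$. Hence
$$F=i\sigma B\ \text{ and }\ \|U_y(\cdot,-h)-B\|_{L^2}<\|B\|_{L^2}\quad\Longrightarrow\quad F=0.\tag{5}$$

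## 4. The linearization is surjective

**Proposition 4.** *In both models, $D\mathcal G_\infty(0)$ is onto if $m_0$ is large enough.*

In this section $\lambda$ and $F$ denote derivatives at $z=0$ in the direction $(\psi,s)$. Put
$$f(x)=\operatorname{Im}\psi(x),\qquad g(x)=\operatorname{Im}\psi(x-ih).$$
Every pair of real functions $(f,g)\in\mathcal A^2_{h+\varepsilon}\times\mathcal A^2_\varepsilon$ *with equal means* arises in this way, from
$$\psi(\zeta)=if_0+i\sum_{m\ne0}\frac{g_m-e^{-mh}f_m}{\sinh mh}\,e^{im\zeta}.$$
Even pairs give the symmetry required in the rectangular model.

Let $w$ be the shape derivative of $u$. Both $U$ and $u_0\circ\varphi$ solve (3). So the derivative of $U-u_0\circ\varphi$ solves the unperturbed equation for $|y|<h$, and it equals $w$ for $0<y<h$. It therefore extends $w$ down to $y=-h$, and
$$\begin{gathered}(\Delta+Q_\infty)w=\chi(\lambda_1u_1+\lambda_2u_2)\quad(-h<y<H),\\ w|_{y=0}=-f\,\partial_yu_0,\qquad w|_{y=H}=-s\,\partial_yu_0,\qquad F=w(\cdot,-h)+gB.\end{gathered}\tag{6}$$
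We solve (6) mode by mode.

### 4.1 The annular model

Put $A_r=rC'(r)$ and $W_m(r,r')=J_m(r)Y_m(r')-J_m(r')Y_m(r)$. Define
$$\mu_m=\frac{W_m(a,c)}{W_m(b,c)},\quad\nu_m=\frac{W_m(b,a)}{W_m(b,c)}\quad(|m|\ne1),\qquad\mu_{\pm1}=\frac{A_b}{A_a},\quad\nu_{\pm1}=0.$$
These numbers are real and even in $m$.

**Lemma 5.** *One can choose $a$ so that $H>h$ and*

1. *$W_m(b,c)\ne0$ for $|m|\ne1$;*
2. *$\mu_{j+1}\ne\mu_{j-1}$ for $j=1$ and for $j\ge3$;*
3. *$\mu_3+\nu_3A_b/A_c\ne\mu_1$.*

Condition 1 says that the Dirichlet kernel of $\mathcal C$ is spanned by $u_1$ and $u_2$.

*Proof.* The phase $\vartheta=\arg(J_1+iY_1)$ is analytic, with $\vartheta'>0$ and $\vartheta'(\infty)=1$. We have $\vartheta(b)=\vartheta(a)+\pi$ and $\vartheta(c)=\vartheta(a)+3\pi$. So $b$ and $c$ are analytic in $a\in(0,\infty)$. As $a\to\infty$ we have $b-a\to\pi$ and $c-b\to2\pi$, so $H>h$ for large $a$.

By analyticity, each of the countably many conditions in 1–3 either fails identically or fails only on a discrete set. It therefore suffices to verify each one as $a\to0$. In this limit
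$$b\to b_0=j_{1,1}\approx3.83,\qquad c\to c_0=j_{1,3}\approx10.17.$$

We first show that $W_m(b_0,c_0)\neq0$ for $m\ge0$, $m\ne1$. Suppose that a nonzero solution of Bessel's equation of order $m$ vanishes at $b_0$ and $c_0$. We use Sturm's theorems and the tables in [1, Ch. 9].

- *Case $m\ge7$.* The function $J_m$ has no zero in $[b_0,c_0]$, since $j_{7,1}>11$. This contradicts Sturm separation.
- *Case $2\le m\le6$.* The values $J_6(4)\approx0.0491$, $Y_6(4)\approx-1.5007$, $J_6(10)\approx-0.0145$ and $Y_6(10)\approx0.2804$ give $W_6(4,10)<0$. But $W_6(4,r)>0$ just to the right of $r=4$. So $W_6(4,\cdot)$ has two zeros in $[4,10]$, and our solution has a zero there. It then has three zeros in $[b_0,c_0]$, so $J_1$ has two zeros in $(b_0,c_0)$. This is false.
- *Case $m=0$.* Comparison with $J_1$ gives at least four zeros in $[b_0,c_0]$. Consecutive zeros are at least $\pi(1+1/(4b_0^2))^{-1/2}>3$ apart, which is impossible.

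Next, $J_m(c_0)\ne0$ for $m\ge0$, $m\ne1$. This is Siegel's theorem that Bessel functions of distinct nonnegative integer orders have no common positive zero [20, §15.28]. Hence $\mu_m/Y_m(a)$ has a nonzero limit as $a\to0$. Thus $|\mu_{j+1}/\mu_{j-1}|\to\infty$, which gives 2.

For 3, rescale $C$ so that $C\to J_1$. Then $A_a\sim a$, so $\mu_1=O(1/a)$. At a zero of $J_1$ one has $rJ_1'J_3=-4J_0^2$. Therefore
$$\frac{\mu_3+\nu_3A_b/A_c}{Y_3(a)}\longrightarrow\frac{4\,(J_0(c_0)^2-J_0(b_0)^2)}{c_0J_1'(c_0)\,W_3(b_0,c_0)}.$$
The limit is nonzero because $J_0^2+J_1^2$ is strictly decreasing. Since $|Y_3(a)|\asymp a^{-3}$, this gives 3. ∎

Put $P=-A_bf$, $G=A_ag$ and $S=-A_cs$. Write $\lambda_1u_1+\lambda_2u_2=C(be^y)(\lambda_+e^{ix}+\lambda_-e^{-ix})$, and let $I=\int\chi\,C(be^y)^2dy$. Then (6) gives
$$F_m=G_{m-1}+\mu_mP_{m-1}+\nu_mS_{m-1},$$
$$I\lambda_+=A_bP_0-A_cS_0,\qquad I\lambda_-=A_bP_{-2}-A_cS_{-2}.$$
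For $m=\pm1$ these follow from Green's identity with $C(be^y)$ on $(-h,0)$ and on $(0,H)$. Let $S$ contain only the modes $0,\pm2$. The system splits into blocks indexed by $j\ge0$.

*The block $j=0$.* Since $f_0=g_0$, we have $F_1=(A_a-A_b^2/A_a)f_0$. The coefficient is nonzero because
$$\big((rC')^2+(r^2-1)C^2\big)'=2rC^2.$$
So $f_0$ and $S_0$ control the real parts of $F_1$ and $\lambda_+$. The unknowns $\sigma$ and $\tau$ in (4) supply the imaginary parts.

*The block $j=2$.* The map $(P_2,G_2,S_2)\mapsto(F_3,\overline{F_{-1}},\overline{\lambda_-})$ is invertible by condition 3.

*The other blocks.* Here
$$F_{1+j}=G_j+\mu_{j+1}P_j,\qquad\overline{F_{1-j}}=G_j+\mu_{j-1}P_j,$$
which is invertible by condition 2. The large-order asymptotics of Bessel functions give $\mu_m\sim e^{|m|h}$. Consequently
$$e^{jh}|P_j|+|G_j|\le\mathrm{const}\,(|F_{1+j}|+|F_{1-j}|).$$
So $F\in\mathcal A^2_\varepsilon$ yields $P\in\mathcal A^2_{h+\varepsilon}$ and $G\in\mathcal A^2_\varepsilon$. This proves Proposition 4 for the annular model.

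### 4.2 The rectangular model

Subscripts now denote sine coefficients. We have $\partial_yu_0=2\sin x\,(1+i\cos x)$ at $y=0$ and $y=H$, and $B=2\sin x\,(1-i\cos x)$. Put
$$P=-2f\sin x,\qquad G=2g\sin x,\qquad S=-2s\sin x.$$
For $\rho>0$, division by $\sin x$ is bounded on the odd functions in $\mathcal A^2_\rho$. Indeed, these functions vanish at the zeros of $\sin x$, and none of those zeros lies on $|\operatorname{Im}x|=\rho$.

So $P\in\mathcal A^2_{\pi+\varepsilon}$ and $G\in\mathcal A^2_\varepsilon$ are arbitrary real odd functions, subject only to the condition of equal means:
$$\sum_{m\text{ odd}}(P_m+G_m)=0.\tag{7}$$
For the moment let $S$ be any real sine polynomial.

For $m\ge3$ put $\kappa_m=\pi\sqrt{m^2-5}$, and define
$$\mu_m=\frac{\sinh5\kappa_m}{\sinh4\kappa_m},\quad\nu_m=\frac{\sinh\kappa_m}{\sinh4\kappa_m},\qquad\mu_1=1,\quad\mu_2=-1,\quad\nu_1=\nu_2=0.$$
Then $w_m(-\pi)=\mu_mw_m(0)-\nu_mw_m(4\pi)$. Regarding $\mu$ and $\nu$ as multipliers, we get
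$$F=(1-i\cos x)G+\mu[(1+i\cos x)P]-\nu[(1+i\cos x)S].$$
Thus $\operatorname{Re}F=G+\mu P-\nu S$. The function $E=2(\operatorname{Im}F+\cos x\operatorname{Re}F)$ does not involve $G$. With $M_m=\mu_m+\mu_{m+1}$ and $N_m=\nu_m+\nu_{m+1}$, its coefficients are $E_1=0$ and
$$E_m=M_{m-1}P_{m-1}+M_mP_{m+1}-N_{m-1}S_{m-1}-N_mS_{m+1}\qquad(m\ge2).$$
Put $d=P-S$. Green's identity on $(0,H)$ gives, with constants $I_1,I_2>0$,
$$I_1\lambda_1=2d_1+id_2,\qquad I_2\lambda_2=d_2+\tfrac i2(d_1+d_3).$$

We have found two constraints, $E_1=0$ and $I_1\operatorname{Im}\lambda_1=I_2\operatorname{Re}\lambda_2$. The direction $F=iB$ violates the first, since it has $E_1=5$. The direction $\lambda=i(1,i)$ violates the second. So $\sigma$ and $\tau$ remove both constraints.

We choose $G$ to match $\operatorname{Re}F$. Then (7) prescribes the value of
$$J=\sum_{m\text{ odd}}\big((\mu_m-1)P_m-\nu_mS_m\big).$$
It remains to show that the following map is onto:
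$$(P,S)\longmapsto\big(d_1,d_2,d_3,J,(E_m)_{m\ge2}\big).\tag{8}$$

*The range has finite codimension.* For $m\ge3$, the sequence $\mu_m>1$ is strictly increasing and $\nu_m>0$ is strictly decreasing. Also $\mu_m\sim e^{\pi m}$ and $\nu_m\sim e^{-3\pi m}$. Take $S=0$ and put $\tilde P_m=M_mP_m$. Then
$$E_{m+1}=\tilde P_m+\frac{M_{m+1}}{M_{m+2}}\tilde P_{m+2}\quad(m\ge2),\qquad\sup_{m\ge2}\frac{M_{m+1}}{M_{m+2}}<1.$$
A Neumann series in $\mathcal A^2_\varepsilon$ solves this for any given $(E_m)_{m\ge3}$, and gives $P\in\mathcal A^2_{\pi+\varepsilon}$. So already for $S=0$ the range of (8) has finite codimension, and is therefore closed. It now suffices to prove that the full range is dense. Finitely many $S$ will then suffice, which fixes $m_0$.

*The range is dense.* Suppose that
$$\sum_{m\ge2}t_mE_m+\ell J+\sum_{j=1}^3\ell_jd_j=0$$
for all $P$ and $S$. Take $P=\sin mx$ or $S=\sin mx$, with $m\ge4$. This gives
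$$\begin{aligned}M_{m-1}t_{m-1}+M_mt_{m+1}&=-\ell\,(\mu_m-1)\,\mathbf 1_{m\text{ odd}},\\ N_{m-1}t_{m-1}+N_mt_{m+1}&=-\ell\,\nu_m\,\mathbf 1_{m\text{ odd}}.\end{aligned}\tag{9}$$
Divide the rows by $\mu_m$ and $\nu_m$. The matrix then tends to the invertible matrix
$$\begin{pmatrix}1+e^{-\pi}&1+e^{\pi}\\1+e^{3\pi}&1+e^{-3\pi}\end{pmatrix}.$$
Hence $(t_{m-1},t_{m+1})$ converges as $m\to\infty$ through odd values. Both entries must have the same limit $t_\infty$, so
$$(2+2\cosh\pi)t_\infty=-\ell=(2+2\cosh3\pi)t_\infty.$$
Thus $\ell=0$.

By monotonicity, the determinant $M_{m-1}N_m-M_mN_{m-1}$ of (9) is negative for every $m\ge4$. So $t_m=0$ for $m\ge3$. Now $P=S=\sin3x$ gives $t_2(\mu_3-1-\nu_3)=0$. Since $\sinh5\kappa>\sinh4\kappa+\sinh\kappa$ for $\kappa>0$, we get $t_2=0$. Finally all $\ell_j$ vanish. This proves Proposition 4. ∎

## 5. Opening the cavity: proof of Theorem 1

We use the following form of the implicit function theorem twice.

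**Lemma 6.** *Let $\mathcal G$ be a $C^2$ map between real Hilbert spaces, with $\mathcal G(\xi_*)=0$ and $D\mathcal G(\xi_*)$ onto. Suppose that maps $\mathcal G_j$ are uniformly bounded in $C^2$ on a ball about $\xi_*$ and converge to $\mathcal G$ uniformly there. Then for large $j$ they have zeros $\xi_j\to\xi_*$ at which $D\mathcal G_j$ is onto. If the $\mathcal G_j$ depend continuously on a parameter, and the hypotheses hold uniformly in it, then the $\xi_j$ are continuous in the parameter and converge uniformly.*

*Proof.* By interpolation, $D\mathcal G_j\to D\mathcal G$ uniformly on a smaller ball. Let $\mathcal R$ be a bounded right inverse of $D\mathcal G(\xi_*)$. Apply the contraction principle to $v\mapsto v-\mathcal G_j(\xi_*+\mathcal Rv)$. ∎

### Step 1. Fixing $L$

By (1) and Lemma 3, the maps $\mathcal G_L$ are uniformly bounded in $C^2$ near $0$. They converge uniformly to $\mathcal G_\infty$. Here we use that, by Montel's theorem, convergence in the band and boundedness on $\mathcal N_{3\varepsilon}$ imply convergence on $\mathcal N_{2\varepsilon}$.

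By Proposition 4 and Lemma 6, for large $L$ the map $\mathcal G_L$ has a zero $(z_*,\tau_*,\sigma_*)$ near $0$ with surjective derivative. Fix $L$ so large that the inequality in (5) also holds there. For $n=2$ the zero is $0$ itself.

Let $(u^c_z,\lambda^c_z)$ be the solution of (2), pulled back to $\mathcal C$ and extended by zero.

### Step 2. The wall

We choose a smooth body $O$ around the cavity.

- In the annular model, $O$ is a Jordan domain containing the disc $|Z|<c$, and away from the axis if $n\geq3$.
- In the rectangular model, $O$ is a Jordan domain containing $\mathcal C$ and $[0,\pi]\times[-2\pi,0]$. If $n\ge3$, we extend it to the axis so that it sweeps out a smooth topological ball.

At first we let $\partial O$ meet $\overline{\mathcal C}$ exactly in a closed arc interior to the roof.

Let $u^e_z$ be the total field of the obstacle $\Theta_zO$, pulled back by $\Theta_z$ and extended by zero. It is not identically zero, because an entire radiating solution vanishes. Also $u^c_{z_*}$ is close to $u_0$. By unique continuation, the normal derivatives of $u^e_{z_*}$ and $u^c_{z_*}$ are nonzero on dense open subsets of the arc. Choose an interior point $p=x_p+iH$ of the arc where both are nonzero.

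Now push $\partial O$ outwards by a smooth small amount everywhere except at $p$. By continuous dependence on the domain, the normal derivative of $u^e_{z_*}$ at $p$ stays nonzero. The solid $K_0=\overline O\setminus\mathcal C$ is now pinched at the single point $p$. Near $p$ it is
$$\{H\le y\le H+\varrho(x)\},\qquad0<\varrho(x)\le\mathrm{const}\,|x-x_p|^2\quad(x\ne x_p).$$
Obtain $K_\delta\subset K_0$ by removing the part $|x-x_p|\le\delta$ of this thin wall and rounding the two ends smoothly within $|x-x_p|\le2\delta$. The complement of $K_\delta$ is connected.

### Step 3. The opened problem

Take a large ball $\mathcal B\subset\mathbb R^n$ centred on the axis. For $\delta\ge0$ let $\mathcal V_\delta$ consist of the functions in $H^1(\mathcal B)$ that vanish on $K_\delta$ and are axially symmetric if $n\ge3$. Norms below are $H^1$ norms.

Let $\Lambda$ be the outgoing Dirichlet-to-Neumann map of $\partial\mathcal B$. Let $\mathfrak a_z$ be the pull-back by $\Theta_z$, acting on profiles, of the form
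$$\int_{\mathcal B}(\nabla u\cdot\nabla\bar v-k^2u\bar v)-\int_{\partial\mathcal B}(\Lambda u)\bar v.$$
It is smooth in $z$. Moreover $\mathfrak a_{z_*}=\mathfrak b+\text{compact}$, where $\mathfrak b$ is Hermitian and coercive, and this splitting does not depend on $\delta$.

Put $e_j(v)=\int_{\mathcal C}\chi u_j\bar v\,dx\,dy$. For $t\in\mathbb C$ we seek $(u,\lambda)\in\mathcal V_\delta\times\mathbb C^2$ with
$$\begin{gathered}\mathfrak a_z(u,v)+\sum_j\lambda_je_j(v)=t\int_{\partial\mathcal B}(\partial_ru^i-\Lambda u^i)\bar v\qquad(v\in\mathcal V_\delta),\\ e_j(u)=e_j(u_0)\qquad(j=1,2).\end{gathered}\tag{10}$$
This describes scattering of $tu^i$ by $\Theta_zK_\delta$, with the source and the normalization of (2).

For $\delta=0$ the problem splits into the cavity problem and the exterior problem. It is therefore invertible, with solution $(u_z^c+tu_z^e,\lambda^c_z)$.

*The operator in (10) is uniformly invertible for small $\delta$ and $z$ near $z_*$.* It has index zero and is continuous in $z$ uniformly in $\delta$. So it suffices to prove a uniform lower bound at $z_*$. Suppose there are unit vectors $(u_\delta,\lambda_\delta)$, with $\delta\to0$, whose images tend to zero. A weak limit lies in $\mathcal V_0\times\mathbb C^2$. Since $\mathcal V_0\subset\mathcal V_\delta$, it solves the homogeneous problem for $\delta=0$, so it vanishes. Testing with $u_\delta$ and using compactness now gives $\mathfrak b(u_\delta,u_\delta)\to0$. This is a contradiction.

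We next estimate the effect of the hole. For $v\in\mathcal V_\delta$, the traces on $\partial\mathcal C$ and $\partial O$ are supported in the hole, where $|x-x_p|\le2\delta$. A function supported in such an interval has $L^2$ norm at most $\mathrm{const}\,\delta^{1/2}$ times its $H^{1/2}$ norm. The removed part of the wall has area $O(\delta^3)$. By Cauchy–Schwarz, integrating over the hole,
$$\begin{aligned}\int|v(x,H)|\,dx&\le\mathrm{const}\,\delta\|v\|,\\ \int|v(x,H+\varrho(x))-v(x,H)|\,dx&\le\mathrm{const}\,\delta^{3/2}\|v\|.\end{aligned}\tag{11}$$

Insert $(u_z^c+tu_z^e,\lambda_z^c)$ in (10). By Green's formula, the left side exceeds the right side by
$$\mathfrak r(v)=\int\alpha_z(x)\,\overline{v(x,H)}\,dx+t\int\beta_z(x)\,\overline{v(x,H+\varrho(x))}\,dx.\tag{12}$$
Here $\alpha_z$ and $\beta_z$ are the outward conormal derivatives of $u_z^c$ and $u_z^e$, as densities with respect to $dx$. By elliptic regularity they are bounded and jointly continuous near $(z_*,x_p)$. By Step 2,
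$$\alpha:=\alpha_{z_*}(x_p)\ne0,\qquad\beta:=\beta_{z_*}(x_p)\ne0.$$
By (11) and uniform invertibility, the solution of (10) satisfies
$$\|u-u_z^c-tu_z^e\|+|\lambda-\lambda^c_z|=O(\delta),\tag{13}$$
uniformly for $z$ near $z_*$ and bounded $t$.

Now set
$$t=i\theta\alpha/\beta,\qquad-1\le\theta\le1.$$
Define $\mathcal G_{\delta,\theta}$ by formula (4), applying Lemma 3 to $u\circ\Theta_z^{-1}$, where $(u,\lambda)$ solves (10). These maps are uniformly bounded in $C^2$, and by (13) they converge uniformly to $\mathcal G_L$ as $\delta\to0$.

Lemma 6 gives zeros $(z,\tau,\sigma)(\delta,\theta)$. They are continuous in $\theta$ and tend uniformly to $(z_*,\tau_*,\sigma_*)$. By (5), for small $\delta$ these zeros satisfy
$$F=0,\qquad\chi(\lambda_1u_1+\lambda_2u_2)=i\tau\chi u_0.\tag{14}$$
It remains to make the real number $\tau$ vanish.

### Step 4. Balancing the energy

We work at the zeros just found. All error terms are uniform in $\theta$.

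Let $\mathfrak m(v)=\int v(x,H)\,dx$, integrated over the hole. Define $\omega_\delta\in\mathcal V_\delta$ by
$$\mathfrak b(\omega_\delta,v)=\overline{\mathfrak m(v)}\qquad(v\in\mathcal V_\delta).$$
The norm of $\mathfrak m$ on $\mathcal V_\delta$ is comparable to $\delta$. The upper bound is (11). For the lower bound, test with a bump function of radius $\delta$ centred at $p$. Hence
$$\mathfrak m(\omega_\delta)=\mathfrak b(\omega_\delta,\omega_\delta)\asymp\delta^2.$$

Any weak limit of $\omega_\delta/\delta$ lies in $\mathcal V_0$ and is $\mathfrak b$-orthogonal to $\mathcal V_0$. So $\omega_\delta/\delta\rightharpoonup0$. By compactness, and because $z\to z_*$,
$$\mathfrak a_z(\omega_\delta,v)=\overline{\mathfrak m(v)}+o(\delta)\|v\|,\qquad e_j(\omega_\delta)=o(\delta).$$
By (11) and (12), $\mathfrak r(v)=(\alpha+t\beta)\overline{\mathfrak m(v)}+o(\delta)\|v\|$. Uniform invertibility therefore sharpens (13) to
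$$u=u_z^c+tu_z^e-\alpha(1+i\theta)\,\omega_\delta+o(\delta).\tag{15}$$

Put $I_0=\int_{\mathcal C}\chi|u_0|^2>0$. Test (10) with $v=u^c_z$. Using (14) and the normalization, we get $\mathfrak a_z(u,u_z^c)=-i\tau I_0$. Since $u^c_z$ vanishes on $\partial\mathcal B$, it follows that $\mathfrak a_z(u^c_z,u)=i\tau I_0$.

On the other hand, Green's formula in $\mathcal C$ gives
$$\mathfrak a_z(u_z^c,u-u_z^c)=\int\alpha_z(x)\,\overline{u(x,H)}\,dx.$$
The source terms drop out because $e_j(u-u_z^c)=0$. The number $\mathfrak a_z(u^c_z,u^c_z)$ is real, and $u^c_z$ and $u^e_z$ have zero trace on the roof. Taking imaginary parts and using (11) and (15), we obtain
$$I_0\tau=\operatorname{Im}\big(-|\alpha|^2(1-i\theta)\big)\,\mathfrak m(\omega_\delta)+o(\delta^2)=\theta\,|\alpha|^2\,\mathfrak m(\omega_\delta)+o(\delta^2).$$
Fix a small $\delta$. Then $\tau<0$ at $\theta=-1$ and $\tau>0$ at $\theta=1$. So $\tau=0$ for some $\theta$.

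### Step 5. Conclusion

For this $\theta$ let $D_2$ be the interior of $\Theta_zK_\delta$. Since $\lambda=0$, the function $\tilde u=u\circ\Theta_z^{-1}$ is the total field of $D_2$ for the incident wave $tu^i$. It is nonzero by the normalization in (10). The exterior of $D_2$ is connected, so uniqueness for the direct problem forces $t\ne0$.

Let $\Omega=\varphi(\{-h<y<0\})$, with $0<x<\pi$ in the rectangular model, and put
$$D_1=D_2\setminus\overline\Omega.$$
By Lemma 3, $U\circ\varphi^{-1}$ continues $\tilde u$ as a solution across $\Gamma$ into $\Omega$. It vanishes on $\Sigma$ because $F=0$. In the rectangular model it also vanishes on the sides of $\Omega$, by oddness. Hence the continued function $\tilde u/t$ is the total field of $D_1$ for $u^i$, and its restriction is the total field of $D_2$.

In the annular model, each obstacle consists of a smooth C-shaped shell and a core bounded by the analytic curve $\Gamma$ or $\Sigma$. This proves (a).

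In the rectangular model, each planar section is a Jordan domain whose boundary is smooth except at the four corners of the cavity. The angles there are right angles, by the symmetry of $\psi$ and $s$. For $n\ge3$ the section meets the axis in one segment, so it sweeps out a topological ball. This proves (b). ∎

## 6. Proof of Corollary 2

Apply Theorem 1(a) in $\mathbb R^5$ to the incident field $w$. Rotate the two meridian sections in $\mathbb R^3$ instead of $\mathbb R^5$. If $w_1,w_2$ are the five-dimensional total fields, put
$$\mathbf U_j=w_j(X_1,r)\,(0,-X_3,X_2),\qquad r=|X'|.$$
Since $(\partial_1^2+\partial_r^2+3r^{-1}\partial_r+k^2)w_j=0$, we have $(\Delta+k^2)\mathbf U_j=0$ and $\nabla\cdot\mathbf U_j=0$. So $\mathbf U_j$ solves the Lamé system with shear wave number $k$. It is also a Maxwell electric field.

The scattered part of $w_j$ has an outgoing expansion of order $|X|^{-2}$. Hence the components of the scattered part of $\mathbf U_j$ satisfy the three-dimensional Sommerfeld condition. For divergence-free solutions this gives the Kupradze and Silver–Müller conditions.

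On the boundary $\mathbf U_j=0$, which gives both the rigid and the perfectly conducting condition. The condition of the fourth kind also requires the normal traction to vanish. For a divergence-free field this traction is a multiple of $\nu\cdot\partial_\nu\mathbf U_j$, where $\nu$ is the normal. It vanishes because $\partial_\nu\mathbf U_j$ is azimuthal. Finally, $\mathbf U_1=\mathbf U_2$ outside the larger obstacle. ∎
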